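\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\tn}[1]{\lVert#1\rVert_{T}}
\newcommand{\on}[1]{\lVert#1\rVert_{1}}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\fee}{fee}
\DeclareMathOperator{\Ent}{Ent}

\title{Tight Bounds on Fast Nearest Neighbor Search for Optimal Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nearest neighbor search in the Wasserstein-$1$ distance among $n$ distributions on $s$ points of $\R^d$. The best published approximation with polynomial space and sublinear query time is $\widetilde O(\log s)$.

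We give a data structure with polynomial space and query time $\poly(s,d,\log n)$. Its approximation is $O(\sqrt{\log\log s})$ for the Euclidean ground metric and $O(\log\log s)$ for the $\ell_1$ ground metric. We prove that both bounds are optimal for randomized decision trees, and more generally for asymmetric communication protocols. In this model we determine the whole tradeoff: for $p\in\{1,2\}$, approximation $c$ over $\ell_p$ costs space $n^{(\log s)^{\Theta(1/c^p)}}$.
\end{abstract}

\section{Introduction}

Let $\mu,\nu$ be finitely supported distributions on $\R^d$, and let $|x-y|$ be the $\ell_p$ distance, which we call the \emph{ground metric}. The Wasserstein-$1$ distance, also known as the Earth Mover's Distance, is
\[
W_1(\mu,\nu)=\min_\tau\sum_{x,y}\tau(x,y)\,|x-y|,
\]
where $\tau$ ranges over the couplings of $\mu$ and $\nu$. It is a standard way to compare images, and to compare documents viewed as sets of word embeddings~\cite{KSKW15}. These applications need to search large collections for the item closest to a query.

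We consider \emph{$s$-point distributions}: those whose masses are all multiples of $1/s'$, for some $s'\le s$ that may depend on the distribution. Uniform distributions on at most $s$ points are the main example. In the \emph{$c$-approximate near neighbor problem} we preprocess a radius $r$ and a dataset $P$ of $n$ such distributions. Given a query $\nu$ within distance $r$ of some member of $P$, we must report a member within distance $cr$. Nearest neighbor search reduces to this problem, at the cost of a constant factor in $c$ and polylogarithmic factors in space and time~\cite{HIM12}. We ask how small $c$ can be when the space is polynomial and the query time is polylogarithmic in $n$.

\subsection{Prior work}

Charikar~\cite{Cha02} and Indyk and Thaper~\cite{IT03} embedded $W_1$ into $\ell_1$ through random trees. Andoni, Indyk and Krauthgamer~\cite{AIK08} adapted this approach to high dimension, which leads to approximation $O(\log^2s)$. Our starting point is the paper of Backurs, Dong, Indyk, Razenshteyn and Wagner~\cite{BDIRW20}. Their Flowtree estimator evaluates a tree flow in the ground metric. It finds an $O(\log^2s)$-approximate nearest neighbor by a fast scan of the dataset. Chen, Jayaram, Levi and Waingarten~\cite{CJLW22} improved the analysis of tree flows to $\widetilde O(\log s)$. Jayaram, Waingarten and Zhang~\cite{JWZ24} then obtained approximation $\widetilde O(\log s)$ for $p\in[1,2]$, with space $n^{1+\epsilon}\poly(s,d)$ and query time $n^\epsilon\poly(s,d)$. This is the best bound we know of.

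The factor $\log s$ is a barrier for these methods. Over the hypercube, it is necessary for embeddings into $\ell_1$~\cite{KN06}, and for hashing in which close pairs collide with constant probability~\cite{AIK08,JWZ24}. Kapralov and Panigrahy~\cite{KP12} proved cell-probe lower bounds for $W_1$ by applying the method of~\cite{PTW10} to quotients of the hypercube. These do not exclude a constant approximation in space $\poly(n,s,d)$.

The closest analogue of our results concerns $\ell_\infty^d$. There, Indyk~\cite{Ind01} obtained approximation $O(\log\log d)$ with a decision tree, and Andoni, Croitoru and P\u atra\c scu~\cite{ACP08} showed that this is optimal for decision trees.

\subsection{Our results}

\paragraph{Pricetree.}
We introduce a search tree whose nodes are built from the dual variables, or \emph{prices}, of regularized transport problems. For $p\in\{1,2\}$ and every $c$ above an absolute constant, it has query time $\poly(s,d,\log n)$ and space
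\[
n^{O\left((\log s)^{O(1/c^p)}\right)}\cdot\poly(s,d)
\]
(Theorem~\ref{thm:upper}). In particular:
\begin{itemize}
\item \textit{Polynomial space} gives approximation $O(\sqrt{\log\log s})$ over $\ell_2$ and $O(\log\log s)$ over $\ell_1$.
\item \textit{Constant approximation} is possible in space $n^{O((\log s)^\epsilon)}\poly(s,d)$, for every fixed $\epsilon>0$.
\end{itemize}

\paragraph{A matching lower bound.}
For every fixed $p\ge1$, a randomized decision tree with approximation $c$ that reads at most $n^{0.9}$ bits per query must have size $n^{(\log s)^{\Omega(1/c^p)}}$, once this exponent exceeds a constant (Theorem~\ref{thm:lower}). This holds already for uniform distributions in dimension $O(\log s)$. It also holds for cell-probe data structures with a constant number of probes. Hence the best approximation for decision trees of polynomial size is
\[
\Theta\big(\sqrt{\log\log s}\big)\ \text{ over }\ell_2,
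\qquad
\Theta(\log\log s)\ \text{ over }\ell_1 .
\]
So the Euclidean ground metric is provably the easier of the two.

\paragraph{Scope.}
The results are asymptotic. The constants are very large, and we report no experiments. Our space is a large polynomial, whereas that of~\cite{JWZ24} is nearly linear. Splitting the dataset into small groups gives our approximation in space $n^{1+\epsilon}\poly(s,d)$, but with query time $n^{1-\Omega(\epsilon)}\poly(s,d)$. The lower bound covers up to $n^{1/\log s}$ independent trees. It leaves open whether $n^\epsilon$ trees can do better.

\section{Preliminaries: Flows and Protocols}

Logarithms are to base $2$. Inputs are rational, and $\poly(\cdot)$ hides a polynomial dependence on their bit length.

\paragraph{Flows.}
Let $Z$ be a finite metric space, with distances written $|u-v|$. A flow $f$ assigns a mass $f(u,v)\ge0$ to each arc, that is, to each ordered pair of distinct points. With $\mathbf 1_u$ the unit mass at $u$, put
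\begin{gather*}
\partial f=\sum_{u,v}f(u,v)(\mathbf 1_u-\mathbf 1_v),\qquad \cost(f)=\sum_{u,v}f(u,v)|u-v|,\\
\load_f(u)=\sum_v\big(f(u,v)+f(v,u)\big)|u-v|.
\end{gather*}
The \emph{transport norm} of a vector $y\in\R^Z$ with zero sum is
\[
\tn y=\min\{\cost(f):\partial f=y\}=\max\{\ip{\phi,y}:\phi\text{ is $1$-Lipschitz}\}.
\]
For distributions on $Z$ we have $W_1(\mu,\nu)=\tn{\mu-\nu}$. For a nonnegative vector $g$, we write $g(S)$ or $g\{\cdots\}$ for its mass on a set.

\paragraph{Protocols.}
We use asymmetric communication~\cite{MNSW98}. Alice holds the query, Bob holds the dataset, and they share random bits. They exchange messages, and then Alice outputs the index of a member of the dataset. The \emph{size} of the protocol is the largest number of transcripts that can occur once the dataset and the random bits are fixed. Its \emph{read cost} is the largest number of bits that Bob sends.

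A decision tree with $S$ nodes is a protocol of size at most $S$: Bob sends the contents of the current node, and Alice names a child. The nodes may depend arbitrarily on the dataset. A cell-probe structure with $S$ cells of $w$ bits and $t$ probes is a protocol of size at most $S^t$ and read cost $tw$.

\section{Pricetree}\label{sec:pricetree}

We describe Pricetree as a protocol, and obtain the data structure by precomputing Bob's side for all short transcripts (see~\cite{AJW25} for another use of this idea). Scale so that $r=1$, and fix $\mu^*\in P$ with $W_1(\mu^*,\nu)\le1$. Since $s$ is only an upper bound, we may assume that it exceeds a large absolute constant. The parameters are an integer $2\le K\le\log s$ and
\[
L=\max\left\{602,\ \left\lceil\frac{\log(7\log s)}{\log K}\right\rceil\right\}.
\]
The approximation will be $O(L^{1/p})$, and the tree will have $n^{K^{O(1)}}$ nodes. All proofs are in the appendix.

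\paragraph{Rounds and tests.}
As in noisy binary search~\cite{EKS16}, Bob keeps a positive weight $w(\mu)$ for each $\mu\in P$. The weights start at $1$, and $W$ denotes their sum. A \emph{test of strength $b\ge1/4$} is a set $G\subseteq P$ with $w(G)\le2^{-b}W$.

In each round Bob sends a node of $\poly(s,d)$ numbers, built from the weights and fresh random bits. Alice either stops with an answer, or sends a self-delimiting reply that selects a test. Bob then multiplies the weights in $G$ by $(1+2^b)/2$ and the others by $1/2$. This does not increase $W$. The \emph{gain} of the round is the change in $\log(w(\mu^*)/W)$. It is always at least $-1$, and it is at least $b/2$ if $\mu^*\in G$. The round has \emph{rate $B$} if, given the past, the expected length of the reply is at most $B$ times the expected gain.

\begin{lemma}\label{lem:tree}
Suppose that every round in which Alice does not stop has rate $B$. Then with probability at least $0.99$ she stops after sending at most $100B\log n$ bits.
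\end{lemma}

\paragraph{Reduction to a small ground set.}
The first part of a node is a net $Z$ of the ground space. If the query is far from $Z$, then one of its points is rare in the dataset, and a short sketch of that point is a good reply. Otherwise we move everything to $Z$. A similar split between dense and sparse regions appears in~\cite{JWZ24}.

A \emph{core instance with noise $\delta$} consists of a metric space $Z$ with $|Z|\le s^3$, a set $P_1\subseteq P$ containing $\mu^*$, zero-sum vectors $v_\mu\in\R^Z$ for $\mu\in P_1$ known to Bob, and a zero-sum vector $y$ known to Alice. Writing $v_*=v_{\mu^*}$, we require the following.
\begin{itemize}
\item[(C1)] $\tn{v_\mu}\le1$, $\tn y\le1$, and $\tn{y-v_*}\le\delta$.
\item[(C2)] If $G\subseteq P_1$ and $\tn{v_\mu-v_{\mu'}}<1/10$ for all $\mu,\mu'\in G$, then $w(G)\le W/2$.
\item[(C3)] If $p=2$, then $Z$ lies in Euclidean $\R^k$ with $k=O(\log s)$, and its nonzero distances lie in $[1/(5s),s^2]$.
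\end{itemize}

\begin{lemma}\label{lem:core}
Let $2/s\le\delta\le1$. Bob can prepare the node so that one of three things happens: Alice stops with an answer at distance $O(1/\delta)$; she has a reply of rate $O(1)$; or the players hold a core instance with noise $\delta$. The space $Z$, the set $P_1$ and the vectors $v_\mu$ do not depend on the query.
\end{lemma}

\paragraph{Pricing the features of a flow.}
In a core instance, Alice represents $y$ by a flow and reports one feature of it. Bob chooses a reference measure on the features, and charges a price that grows doubly logarithmically with the excess over the reference. The same doubly exponential scale underlies Indyk's tree for $\ell_\infty$~\cite{Ind01}. The dual prices of nearby inputs turn out to be close, while each high price is rare in the dataset.

Let $\F$ be a polytope of flows described by $\poly(s)$ inequalities. A \emph{feature map of depth $\Lambda\ge2$} for $\F$ is a linear map $\xi$ from flows to $\R^I$, with $|I|\le\poly(s)$, such that for all $f,f'\in\F$:
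\begin{itemize}
\item[(F1)] $\on{\xi(f)}\le C_0$, where $C_0\ge1$ is an absolute constant;
\item[(F2)] $|\xi_i(f)|\le\beta_i$, for given numbers $\beta_i>0$ with $2\on\beta\le2^{K^\Lambda}$;
\item[(F3)] $\tn{\partial f-\partial f'}\le1/50+\on{\xi(f)-\xi(f')}$.
\end{itemize}
We say that $\F$ \emph{captures} $y$ if $\tn{y-\partial f}\le1/100$ for some $f\in\F$.

\begin{lemma}\label{lem:features}
Given a feature map of depth $\Lambda$ for $\F$, Bob can prepare the node so that Alice has a reply of rate $O(K^2)$ whenever $\F$ captures $y$ and $\delta\le c_0/\Lambda$. Here $c_0>0$ is an absolute constant.
\end{lemma}

Taking the arcs themselves as features gives depth $L$, and this is all we need over $\ell_1$.

\paragraph{The Euclidean case.}
Over $\ell_2$ we must tolerate noise of order $1/\sqrt L$, and we use the geometry twice. First, a Euclidean flow is essentially determined by its net mass and its mean direction at each point and scale. This gives very small depth for flows that do not overload any point. For capacities $\gamma\in\R_{>0}^Z$, let
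\[
\F_\gamma=\{f:\cost(f)\le1000,\ \load_f(u)\le\gamma(u)\text{ for all }u\in Z\}.
\]

\begin{lemma}\label{lem:euclid}
If $p=2$ and $\on\gamma\le(\log s)^{K^{O(1)}}$, then $\F_\gamma$ has a feature map of depth $O(\log L)$.
\end{lemma}

Second, if $y$ is not captured, then part of it lies deep inside a region that the dataset rarely uses. Alice spreads that part over nearby points, paying for both the variance of the spread and the shift of its mean. This is a barycentric transport cost in the sense of~\cite{GRST17}. The effect of the noise on the prices then cancels to first order, and a depth of $O(\sqrt L)$ times the displacement suffices. The square root is in the spirit of Ball's Markov type and cotype~\cite{Bal92}.

\begin{lemma}\label{lem:rare}
Let $p=2$. Bob can compute capacities with $\on\gamma\le(\log s)^{K^{O(1)}}$, and prepare the node, so that Alice has a reply of rate $K^{O(1)}$ whenever $\F_\gamma$ does not capture $y$ and $\delta\le10^{-10}/\sqrt L$.
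\end{lemma}

\subsection{Worst-case bounds}

The lemmas combine to give our first theorem.

\begin{theorem}[Pricetree upper bound]\label{thm:upper}
There is an absolute constant $C$ such that the following holds for $p\in\{1,2\}$, $s\ge4$ and $c\ge C$. The $c$-approximate near neighbor problem for $s$-point distributions over $\ell_p^d$ is solved by a randomized decision tree with space and expected preprocessing time
\[
n^{C(\log s)^{C/c^p}}\cdot\poly(s,d),
\]
and with query time $\poly(s,d,\log n)$. Each query succeeds with probability at least $0.99$.
\end{theorem}

The second theorem shows that the exponent has the right form.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $p,c\ge1$, and suppose that
\[
K:=\left\lfloor(\log s)^{1/(40(2c)^p)}\right\rfloor\ge800,\qquad s\le n\le2^{\sqrt s},\qquad d\ge12\lceil\log s\rceil .
\]
There is a radius $r$ with the following property. Consider a protocol for the $c$-approximate near neighbor problem over $\ell_p^d$, for uniform distributions on at most $s$ points of $\{0,1\}^d$. If it has read cost at most $n^{0.9}$ and succeeds with probability at least $n^{-1/\log s}$ on every valid input, then its size exceeds $n^{K/400}$.
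\end{theorem}

Thus size $\poly(n,s,d)$ forces $K=O(1)$, that is, $c=\Omega((\log\log s)^{1/p})$. Pricetree itself meets the hypotheses on read cost and success when $n$ exceeds a fixed polynomial in $s$ and $d$, so the two theorems match. A collection of up to $\frac12n^{1/\log s}$ trees, one of which finds the answer with probability $1/2$, is covered by querying a random tree. In the cell-probe model, with words of $w$ bits and $tw\le n^{0.9}$, the theorem gives space $n^{K/(400t)}$ for $t$ probes.

The hard instance represents a string by the uniform distribution on its sharings in the replicated secret sharing scheme of~\cite{ISN87}. Changing one party's share moves the distribution very little, yet it can erase all but a $1/K$ fraction of the information in the string. Still, many shares must change to reach an unrelated string. Representing cosets by uniform distributions is an idea of Khot and Naor~\cite{KN06}.

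\appendix
\section{Proofs}

\subsection{The Tree and the Core Instance}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
The quantity $\log(w(\mu^*)/W)$ starts at $-\log n$ and is never positive. So the gains of any finite number of rounds sum to at most $\log n$. Hence the expected total length of the replies is at most $B\log n$, and Markov's inequality applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
\textbf{The net.} We use a density net, as in~\cite{CDG06}. Call a closed ball \emph{heavy} if the distributions with a support point in it have weight at least $W/s^2$. For each support point $z$ of the dataset, let $t_z$ be the least radius of a heavy ball around $z$. Scan these points by increasing $t_z$, and put $z$ into $Z$ if $|z-z'|>t_z+t_{z'}$ for all $z'$ already in $Z$. The chosen balls are disjoint, and each distribution meets at most $s$ of them. So $|Z|\le s^3$.

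Let $\eta(x)$ be the distance from $x$ to $Z$. Every scanned point has $\eta(z)\le2t_z$. A heavy ball of radius $t$ around any $x$ contains a scanned point $z$ with $t_z\le2t$, so $\eta(x)\le5t$. Thus no ball around $x$ of radius less than $\eta(x)/5$ is heavy.

\textbf{Queries far from the net.} Suppose that $\E_\nu\eta>1000$. Alice samples $z$ with probability proportional to $\nu(z)\eta(z)$. In an optimal coupling of $\nu$ and $\mu^*$, the partner of $z$ is farther than $\eta(z)/100$ with probability at most $100/\E_\nu\eta<0.1$ under this sampling.

Let $\omega\in Z$ be nearest to $z$. For $x\ne\omega$ define
\[
F(x)=\left(\frac{x-\omega}{|x-\omega|},\ \ln|x-\omega|\right)\in\ell_p^{d+1}.
\]
If $|x-z|\le\eta(z)/100$, then $|F(x)-F(z)|\le0.04$. Conversely, if $|F(x)-F(z)|\le0.09$, then $|x-z|\le(0.09+e^{0.09}-1)\eta(z)<0.19\,\eta(z)$.

For $p\in\{1,2\}$ there are public-coin sketches of $O(\log s)$ bits that distinguish distance at most $0.04$ from distance above $0.09$ with error $s^{-3}$~\cite{KOR00,DIIM04}. Alice sends the name of $\omega$ and the sketch of $F(z)$. Let $G$ consist of the distributions with a support point $x\neq\omega$ for which the sketches declare $F(x)$ close to $F(z)$. Then $\E\,w(G)\le(s^{-2}+s\cdot s^{-3})W$. Bob uses $G$ as a test of strength $\log s$, replacing it by the empty set if $w(G)>W/s$. The test contains $\mu^*$ with probability at least $0.9-s^{-3}-2/s\ge0.8$. The expected gain is $\Omega(\log s)$, so the rate is $O(1)$.

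\textbf{Queries near the net.} Now suppose that $\E_\nu\eta\le1000$. Since $\eta$ is $1$-Lipschitz, $\mu^*$ belongs to $P_0=\{\mu\in P:\E_\mu\eta\le1001\}$. Let $\hat\mu$ be obtained from $\mu$ by moving each point to its nearest point of $Z$. Then $W_1(\hat\nu,\hat\mu^*)\le r_0:=2002$.

Bob chooses $\mu_0\in P_0$ and $\rho$, with $\rho$ as small as possible, such that $\{\mu\in P_0:W_1(\hat\mu,\hat\mu_0)\le\rho\}$ has at least half the weight of $P_0$. There are three cases.
\begin{itemize}
\item If $W_1(\hat\nu,\hat\mu_0)>\rho+r_0$, the rest of $P_0$ is a test of strength $1$ that contains $\mu^*$. Alice selects it with $O(1)$ bits.
\item Otherwise, if $\rho\le2r_0/\delta$, Alice stops and outputs $\mu_0$, which is at distance $O(1/\delta)$.
\item Otherwise let $P_1=\{\mu\in P_0:W_1(\hat\mu,\hat\mu_0)\le2\rho\}$, which contains $\mu^*$. Put $v_\mu=\hat\mu-\hat\mu_0$ and $y=\hat\nu-\hat\mu_0$.
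\end{itemize}
It remains to put a metric on $Z$ in the last case. By the minimality of $\rho$, a subset of $P_1$ in which all distances $W_1(\hat\mu,\hat\mu')$ are below $\rho$ has weight at most $W/2$. For $p=1$ we divide the ground metric by $5\rho$, and (C1) and (C2) follow.

For $p=2$, let $\Delta=s^2\rho$, and for distinct $u,v\in Z$ let
\[
D(u,v)^2=(\rho/s)^2+\Delta^2\big(1-e^{-|u-v|^2/\Delta^2}\big).
\]
The Gaussian kernel is positive semidefinite, so $D$ is a Euclidean metric. It satisfies
\[
\tfrac12\min\{|u-v|,\Delta\}\le D(u,v)\le|u-v|+\rho/s,\qquad \rho/s\le D(u,v)\le2\Delta .
\]
By the Johnson--Lindenstrauss lemma, Bob can find an embedding of $Z$ into $\R^{O(\log s)}$ with distances between $D$ and $2D$. He scales it by $1/(5\rho)$. This gives (C3). It also gives (C1), since $r_0/\rho+1/s\le\delta$.

For (C2), suppose that $\tn{v_\mu-v_{\mu'}}<1/10$. Then $\hat\mu$ can be transported to $\hat\mu'$ at cost below $\rho$ under the costs $\min\{|u-v|,\Delta\}$. By integrality, some optimal plan has all its nonzero entries at least $s^{-2}$. This plan uses no arc of length $\Delta$ or more, so $W_1(\hat\mu,\hat\mu')<\rho$.
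\end{proof}

\subsection{Prices and Replies}\label{app:prices}

Fix integers $J,R_0\ge2$, and let $R_j=R_0^{K^j}$. Note that $R_{j+1}\ge R_0R_j$. For $\pi,g\in\R_{\ge0}^I$, split each $g_i$ into nonnegative parts $g_{i,0},\dots,g_{i,J}$ with $g_{i,j}\le R_j\pi_i$ for $j<J$. Let $\fee_\pi(g)$ be the least possible value of $\sum_{i,j}j\,g_{i,j}$. By duality,
\begin{equation}\label{eq:fee}
\fee_\pi(g)=\max_{\alpha\in[0,J]^I}\ \ip{\alpha,g}-\sum_i\pi_i\Psi(\alpha_i),
\qquad \Psi(x)=\sum_{0\le j<J}R_j(x-j)_+ .
\end{equation}
We call a maximizer $\alpha$ a \emph{price vector} of $g$. The slope of $\Psi$ on $(j,j+1)$ lies in $[R_j,2R_j]$. So, for $j<J$,
\begin{equation}\label{eq:sat}
\alpha_i>j\ \Longrightarrow\ g_i\ge R_j\pi_i,
\qquad\qquad
\alpha_i<j+1\ \Longrightarrow\ g_i\le2R_j\pi_i .
\end{equation}
If $j<\alpha_i\le j+1$, then $\Psi(\alpha_i)\le4R_j$. Hence $\pi_i\Psi(\alpha_i)\le4g_i$ for every $i$.

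Next let $\alpha'$ be a price vector of $g'$, for the same $\pi$. If $j=\lfloor\alpha_i\rfloor$ and $\alpha_i'>\alpha_i+1$, then~\eqref{eq:sat} gives $g_i\le2R_j\pi_i\le2(R_j/R_{j+1})g_i'$. Therefore
\begin{equation}\label{eq:cross}
g\{\alpha'>\alpha+1\}\le2\on{g'}/R_0 .
\end{equation}

Below, $\E_\mu$ is the average over $P_1$ with respect to $w$. Bob will minimize expressions of the form $\on\pi+\E_\mu[\,\cdots+\fee_\pi(g_\mu)]$, with $\pi\ge0$ among the variables. These are linear or convex quadratic programs. So after substituting~\eqref{eq:fee} there is a saddle point, with a price vector $\alpha_\mu$ for each $\mu$. Optimality in $\pi$ says that $\E_\mu\Psi(\alpha_\mu(i))\le1$, with equality if $\pi_i>0$. Consequently,
\begin{equation}\label{eq:tail}
w\{\mu\in P_1:\alpha_\mu(i)\ge j+1\}\le W/R_j\quad(j<J),
\qquad\quad \on\pi\le4\,\E_\mu\on{g_\mu}.
\end{equation}

The next lemma turns prices into short replies. It uses rejection sampling, as in~\cite{HJMR10}.

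\begin{lemma}\label{lem:reply}
Let $|I|\le\poly(s)$ and $B,Q\ge1$. Suppose that Bob has a vector $\pi\in\R_{\ge0}^I$ and, for each $i\in I$ and each $j$ in a set of levels, a test $G_{i,j}$ of strength $b_j$. Suppose that Alice has masses $g_{i,j}\ge0$ with sum $\Gamma>0$, where $\Gamma\ge\on\pi/Q$. Assume that:
\begin{itemize}
\item[(a)] for each $j$, either $R_j\ge|I|$, or $g_{i,j}\le R_j\pi_i$ for all $i$;
\item[(b)] the pairs $(i,j)$ with $\mu^*\notin G_{i,j}$ have mass at most $\Gamma/20$;
\item[(c)] $j+\log(QR_j)\le Bb_j$ for each $j$.
\end{itemize}
Then Alice has a reply of rate $O(B)$.
\end{lemma}

\begin{proof}
Let $\Gamma_j=\sum_ig_{i,j}$. Alice ignores the levels with $\Gamma_j<2^{-j}\Gamma/200$, which have total mass at most $\Gamma/100$. Among the others she picks $j$ with probability proportional to $\Gamma_j/b_j$, and sends it in unary. She then conveys an index $i$ with distribution $q_i=g_{i,j}/\Gamma_j$, as follows.

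Let $T_j=200\cdot2^jQR_j$. If $T_j\ge|I|$, she samples $i$ and names it. Otherwise (a) gives $q_i\le T_j\bar\pi_i$, where $\bar\pi=\pi/\on\pi$. The node contains $10\lceil T_j\rceil$ independent samples from $\bar\pi$. Alice accepts a sample $i$ with probability $q_i/(T_j\bar\pi_i)$ and sends the position of the first accepted one, which has distribution $q$. With probability at most $e^{-10}$ none is accepted, and she sends an arbitrary position. By (c), the reply has $O(Bb_j)$ bits.

Let $\mathcal E$ be the event that the selected test misses $\mu^*$. The factor $b_j$ cancels the sampling bias $1/b_j$, so (b) gives
\[
\E[b_j\mathbf 1_{\mathcal E}]\le\big(0.05/0.99+e^{-10}\big)\E b_j\le0.051\,\E b_j .
\]
Since $b_j\ge1/4$, the gain is at least $b_j/2-4.5\,b_j\mathbf 1_{\mathcal E}$. Its expectation is at least $\E b_j/4$.
\end{proof}

\subsection{Feature Maps}

\begin{proof}[Proof of Lemma~\ref{lem:features}]
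Use Section~\ref{app:prices} with $R_0=2$ and $J=\Lambda$. Let $A=800C_0\Lambda$. For $q\in\R^I$, write $|q|$ for its coordinatewise absolute value, and define
\[
H_\pi(q)=\Lambda\on q+\fee_\pi(|q|)=\max_{\zeta\in[-2\Lambda,2\Lambda]^I}\ \ip{\zeta,q}-\sum_i\pi_i\Psi(|\zeta_i|-\Lambda).
\]
It lies between $\Lambda\on q$ and $2\Lambda\on q$. If $\zeta$ is a maximizer, then $(|\zeta|-\Lambda)_+$ is a price vector of $|q|$.

\textbf{Bob's program.} Bob minimizes
\[
\on\pi+\E_\mu\big[A\tn{v_\mu-\partial f_\mu}+H_\pi(\xi(f_\mu)-m)\big]
\]
over $\pi\ge0$, $m\in\R^I$ and $f_\mu\in\F$. He puts $\pi$ and $m$ in the node. At a saddle point, with multipliers $\zeta_\mu$:
\begin{itemize}
\item $\zeta_\mu$ attains the maximum in $H_\pi(\xi(f_\mu)-m)$;
\item $f_\mu$ minimizes $A\tn{v_\mu-\partial f}+\ip{\zeta_\mu,\xi(f)}$ over $\F$;
\item $\E_\mu\zeta_\mu=0$, because $m$ is unconstrained;
\item \eqref{eq:tail} holds for $\alpha_\mu=(|\zeta_\mu|-\Lambda)_+$ and $g_\mu=|\xi(f_\mu)-m|$.
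\end{itemize}
Comparing with the solution that has the same flows and $\pi=m=0$ gives $\E_\mu\on{\xi(f_\mu)-m}\le2C_0$. Hence $\on m\le3C_0$ and $\on\pi\le8C_0$. Also $|m_i|\le\beta_i$, since otherwise moving $m_i$ toward zero would lower the objective.

\textbf{Alice's program.} Alice finds $f\in\F$ minimizing $A\tn{y-\partial f}+H_\pi(\xi(f)-m)$. Let $q=\xi(f)-m$. The second term is at most $8C_0\Lambda=A/100$ throughout $\F$, and $\F$ captures $y$. So $\tn{y-\partial f}\le0.02$. We take $c_0=1/(4\cdot10^6C_0)$, so that $\delta\le1/(4000A)$.

\textbf{Case 1: $\on q\le0.01$.} Let $G$ be the set of $\mu\in P_1$ for which some $f'\in\F$ has $\tn{v_\mu-\partial f'}\le0.025$ and $\on{\xi(f')-m}\le0.01$. Alice's flow shows that $\mu^*\in G$. By (F3), any two members of $G$ have vectors within $0.05+0.02+0.02<0.1$ of each other. By (C2), $G$ is a test of strength $1$, and Alice selects it with $O(1)$ bits.

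\textbf{Case 2: $\on q>0.01$.} Let $f_*,\zeta$ be the flow and multiplier of $\mu^*$, and let $\Pi=\sum_i\pi_i\Psi(|\zeta_i|-\Lambda)$. Using first the optimality of $f$ and then that of $f_*$,
\begin{align*}
A\tn{y-\partial f}+H_\pi(q)
&\le A\delta+A\tn{v_*-\partial f_*}+\ip{\zeta,\xi(f_*)-m}-\Pi\\
&\le A\delta+A\tn{v_*-\partial f}+\ip{\zeta,q}-\Pi\\
&\le2A\delta+A\tn{y-\partial f}+\ip{\zeta,q}-\Pi .
\end{align*}
Let $g_{i,j}$ be an optimal split of $|q_i|$, and let $\sigma_i$ be the sign of $q_i$. The inequality reads
\[
\sum_{i,j}g_{i,j}(\Lambda+j-\sigma_i\zeta_i)\le2A\delta-\Pi .
\]
A term can be negative only if $j<\Lambda$, and then $g_{i,j}\le R_j\pi_i$. So the negative terms sum to at least $-\Pi$, and
\begin{equation}\label{eq:stable}
\sum_{i,j}g_{i,j}(\Lambda+j-\sigma_i\zeta_i)_+\le2A\delta\le\on q/20 .
\end{equation}

We apply Lemma~\ref{lem:reply} with index set $I\times\{\pm1\}$, placing the mass $g_{i,j}$ on the index $(i,\sigma_i)$. The tests are
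\[
G_{(i,\sigma),j}=\{\mu\in P_1:\sigma\zeta_\mu(i)\ge\Lambda+j-1\}.
\]
The variable $\sigma\zeta_\mu(i)$ has mean zero and is at least $-2\Lambda$, and the threshold is at least $\Lambda/2$. So each test has weight at most $\frac45W$, and we take $b_0=b_1=1/4$. For $j\ge2$, \eqref{eq:tail} allows $b_j=\log R_{j-2}=K^{j-2}$.

The reference vector gives $(i,\sigma)$ the mass $\pi_i+\beta_i/\on\beta$. Its total is $O(1)$, so $Q=O(1)$. Condition (a) holds for $j<\Lambda$ by the definition of a split. It holds for $j=\Lambda$ because $g_{i,\Lambda}\le2\beta_i\le R_\Lambda\beta_i/\on\beta$. Condition (b) follows from~\eqref{eq:stable}, and (c) holds with $B=O(K^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:euclid}]
Let $\epsilon=10^{-5}$. For each power of two $\lambda$, let $f_\lambda$ be the part of $f$ on arcs with length in $(\lambda/2,\lambda]$. By (C3) there are $O(\log s)$ relevant scales. Put $V_\lambda(u)=\sum_vf_\lambda(u,v)(u-v)\in\R^k$. For each $u$ and $\lambda$, the features are
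\[
\frac\lambda\epsilon\,(\partial f_\lambda)(u)
\qquad\text{and}\qquad
2^{1-k}\ip{\sigma,V_\lambda(u)}\quad\text{for }\sigma\in\{\pm1\}^k .
\]
There are $\poly(s)$ of them. The first is at most $(2/\epsilon)\load_{f_\lambda}(u)$ in absolute value. By Khintchine's inequality, the second group has $\ell_1$ norm between $|V_\lambda(u)|$ and $2|V_\lambda(u)|$. Also $|V_\lambda(u)|\le\load_{f_\lambda}(u)$. This gives (F1).

For (F2), take $\beta_i=2\gamma(u)/\epsilon$ for the first feature and $\beta_i=2^{1-k}\sqrt k\,\gamma(u)$ for the others. Then $2\on\beta\le(\log s)^{O(1)}\on\gamma$. Since $\log\log s\le LK$, we get $\log(2\on\beta)\le K^{O(1)}L$. So depth $O(\log L)$ suffices.

For (F3) we use the Lasry--Lions regularization~\cite{LL86}. For every $1$-Lipschitz $\phi:\R^k\to\R$ and $T>0$, it gives a differentiable $1$-Lipschitz function $\psi$ with $|\phi-\psi|\le T$ and
\[
|\psi(u)-\psi(v)-\ip{\nabla\psi(u),u-v}|\le|u-v|^2/T\qquad\text{for all }u,v.
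\]
(Explicitly, $\psi(u)=\sup_x\inf_z\big[\phi(z)+|x-z|^2/(2T)-|u-x|^2/T\big]$.)

Extend a given $1$-Lipschitz function $\phi$ from $Z$ to $\R^k$, and let $\psi_\lambda$ be its regularization with $T=\lambda/\epsilon$. Then
\[
\ip{\phi,\partial f_\lambda}=\ip{\phi-\psi_\lambda,\partial f_\lambda}+\sum_u\ip{\nabla\psi_\lambda(u),V_\lambda(u)}+\text{error},
\]
where the error is at most $\epsilon\cost(f_\lambda)$ in absolute value. Subtract the same identity for $f'$ and sum over $\lambda$. Since $|\phi-\psi_\lambda|\le\lambda/\epsilon$ and $|\nabla\psi_\lambda|\le1$, we obtain
\[
\ip{\phi,\partial f-\partial f'}\le\on{\xi(f)-\xi(f')}+2000\,\epsilon .
\]
Maximizing over $\phi$ gives (F3).
\end{proof}

\subsection{Rare Regions}

\begin{proof}[Proof of Lemma~\ref{lem:rare}]
Use Section~\ref{app:prices} with $I=Z$, $J=L$ and $R_0=\lceil\log^2s\rceil$. Since $L=O(\log\log s)$ and $s$ is large, $R_0$ exceeds any fixed multiple of $L^2\log s$. We use this freely.

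\textbf{Step 1: Bob's program.} A \emph{particle} is a pair $(u,\tau)$, where $u\in Z$ and $\tau$ is a power of two in $[s^{-2},s^2]$. There are $h\le5\log s$ values of $\tau$. The cost of spreading the particle according to a distribution $\kappa$ on $Z$, with mean $\bar\kappa\in\R^k$, is
\[
c_{u,\tau}(\kappa)=\frac{\E_{x\sim\kappa}|x-u|^2+|\bar\kappa-u|^2}{\tau^2}.
\]
For $\mu\in P_1$, let $b_\mu$ be the load vector of an optimal flow for $v_\mu$, so $\on{b_\mu}\le2$. Bob gives the particle $(u,\tau)$ mass $b_\mu(u)$, for every $\tau$. He minimizes
\[
\on\pi+\E_\mu\Big[\sum_{u,\tau}b_\mu(u)\,c_{u,\tau}(\kappa_{\mu,u,\tau})+\fee_\pi(g_\mu)\Big],
\qquad g_\mu=\sum_{u,\tau}b_\mu(u)\,\kappa_{\mu,u,\tau},
\]
over $\pi\ge0$ and the distributions $\kappa_{\mu,u,\tau}$. At a saddle point, the distribution of each particle of positive mass minimizes $c_{u,\tau}(\kappa)+\E_\kappa\alpha_\mu$. We have $\on{g_\mu}\le2h$, so $\on\pi\le8h$ by~\eqref{eq:tail}. Bob puts $\pi$ in the node and sets
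\[
\gamma(u)=R_{601}\big(\pi_u+1/|Z|\big).
\]
This has the required total. We write $b_*,g_*,\alpha_*$ for the objects belonging to $\mu^*$.

\textbf{Step 2: a witness supported on a rare region.} Since $\F_\gamma$ does not capture $y$, linear programming duality gives Alice a $1$-Lipschitz $\phi_0$ with
\[
\ip{\phi_0,y}>\frac1{100}+\max_{f\in\F_\gamma}\ip{\phi_0,\partial f}.
\]
The maximum is nonnegative, and it is less than $1$ because $\tn y\le1$.

Call an arc $(u,v)$ \emph{steep} if $\phi_0(u)-\phi_0(v)>|u-v|/1000$. Take a flow $f_0$ of largest cost among those that use only steep arcs and have load at most $\gamma$. Its cost is below $1000$. Otherwise we could scale it to cost $1000$ and get a member $f$ of $\F_\gamma$ with $\ip{\phi_0,\partial f}>1$. Let $\Omega$ be the set of points where the load of $f_0$ equals the capacity. Then $\gamma(\Omega)\le2000$, so
\begin{equation}\label{eq:omega}
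\pi(\Omega)\le2000/R_{601}\qquad\text{and}\qquad\Omega\ne Z .
\end{equation}
By maximality, every steep arc has an endpoint in $\Omega$. So $\phi_0$ is $\frac1{1000}$-Lipschitz on $Z\setminus\Omega$. Subtract an extension of this restriction with the same Lipschitz constant, and divide by two. The result is a $1$-Lipschitz function $\phi_1$ that vanishes outside $\Omega$ and has $\ip{\phi_1,y}\ge1/250$.

\textbf{Step 3: Alice's particles.} Let
\[
\theta=\frac1{20000\sqrt L},\qquad t(u)=\theta\cdot\operatorname{dist}(u,Z\setminus\Omega).
\]
The function $t$ is $\theta$-Lipschitz. Alice solves the dual pair
\[
\min\Big\{\cost(f)+\sum_ut(u)|e(u)|:\ \partial f+e=y\Big\}
=\max\big\{\ip{\phi,y}:\ \phi\text{ is $1$-Lipschitz},\ |\phi|\le t\big\}.
\]
Let $f,e,\phi$ be optimal. Then $\phi(u)-\phi(v)=|u-v|$ whenever $f(u,v)>0$, and $\phi(u)e(u)=t(u)|e(u)|$ for all $u$. Define
\[
a(u)=t(u)|e(u)|+\sum_vf(u,v)|u-v| ,
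\]
and let $\Gamma=\on a$ be the optimal value. The function $\theta\phi_1$ is feasible, so
\[
\Gamma\ge\theta/250=1/(5\cdot10^6\sqrt L),\qquad\text{and hence}\qquad\delta\le\Gamma/1000 .
\]
If $t(u)=0$, then $\phi(u)-\phi(v)\le t(v)\le\theta|u-v|$ for all $v$, so $a(u)=0$. For $u$ with $a(u)>0$, let $\tau(u)$ be the power of two in $[1000\,t(u),2000\,t(u))$. By (C3) it lies in $[s^{-2},s^2]$. Alice gives the particle $(u,\tau(u))$ mass $a(u)$.

We claim that these particles have particles of $\mu^*$ nearby. Let $S$ be any nonempty subset of the support of $a$, and let $S^+=\{x\in Z:|x-u|\le\tau(u)\text{ for some }u\in S\}$. Then
\begin{equation}\label{eq:dom}
a(S)\le2b_*(S^+)+2\delta+3\Gamma/1000 .
\end{equation}
To see this, define
\[
\chi(x)=\max_{u\in S}\left(1-\frac{|x-u|}{1000\,t(u)}\right)_+ .
\]
It equals $1$ on $S$ and vanishes outside $S^+$. Suppose that $\chi(x)>\chi(x')$, and let $u$ attain the maximum at $x$. Then $t(x)\le(1+1000\theta)t(u)\le2t(u)$ and $t(x')\le t(x)+\theta|x-x'|$. Also $\chi(x)-\chi(x')$ is at most $1$ and at most $|x-x'|/(1000\,t(u))$. It follows that, for all $x,x'$,
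\[
|\chi(x)-\chi(x')|\cdot\max\{t(x),t(x')\}\le\tfrac3{1000}|x-x'| .
\]
Now write
\[
(\chi\phi)(u)-(\chi\phi)(v)=\chi(u)\big(\phi(u)-\phi(v)\big)+\big(\chi(u)-\chi(v)\big)\phi(v).
\]
This shows that $\chi\phi$ is $2$-Lipschitz. Evaluating it on $y=\partial f+e$ also gives
\[
\ip{\chi\phi,y}\ge\ip{\chi,a}-\tfrac3{1000}\cost(f)\ge a(S)-3\Gamma/1000 .
\]
On the other hand, $\ip{\chi\phi,y-v_*}\le2\delta$. In the optimal flow for $v_*$, only arcs with an endpoint in $S^+$ contribute to $\ip{\chi\phi,v_*}$, so $\ip{\chi\phi,v_*}\le2b_*(S^+)$. This proves~\eqref{eq:dom}.

\textbf{Step 4: Alice's prices are high.} With $\pi$ fixed, Alice minimizes
\[
\sum_ua(u)\,c_{u,\tau(u)}(\kappa_u)+\fee_\pi(g),\qquad g=\sum_ua(u)\kappa_u .
\]
She obtains a price vector $\alpha$ of $g$ such that each $\kappa_u$ minimizes $c_{u,\tau(u)}(\kappa)+\E_\kappa\alpha$. Staying at $u$ costs at most $L$, so $\E_{x\sim\kappa_u}|x-u|^2\le L\tau(u)^2$. By Markov's inequality,
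\[
\kappa_u(Z\setminus\Omega)\le L\tau(u)^2\big/\operatorname{dist}(u,Z\setminus\Omega)^2\le L(2000\,\theta)^2=1/100 .
\]
By~\eqref{eq:sat} and~\eqref{eq:omega}, the $g$-mass of the points of $\Omega$ with $\alpha<601$ is at most $2R_{600}\pi(\Omega)\le4000/R_0\le\Gamma/100$. Therefore
\begin{equation}\label{eq:high}
g\{\alpha\ge601\}\ge0.98\,\Gamma .
\end{equation}

\textbf{Step 5: the prices of $\mu^*$ are almost as high.} Call a particle of $\mu^*$ of positive mass \emph{bad} if its distribution puts mass more than $1/L$ on $\{\alpha>\alpha_*+1\}$, and \emph{good} otherwise. By~\eqref{eq:cross}, the bad particles have total mass at most $2L\Gamma/R_0\le\Gamma/1000$.

Let $S$ be the set of $u$ in the support of $a$ for which there is no good particle $(u',\tau(u))$ with $|u-u'|\le\tau(u)$. Every $u'\in S^+$ with $b_*(u')>0$ carries a bad particle of mass $b_*(u')$. So $b_*(S^+)\le\Gamma/1000$, and~\eqref{eq:dom} gives $a(S)\le\Gamma/100$.

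Fix $u\notin S$ in the support of $a$, and let $\tau=\tau(u)$ and $\kappa=\kappa_u$. Let $(u',\tau)$ be a good particle with $|u-u'|\le\tau$, and let $\kappa'$ be its distribution. The objective of each particle is linear apart from the squared distance to its mean. So the optimality of $\kappa$ and of $\kappa'$ gives
\begin{align*}
c_{u,\tau}(\kappa')+\E_{\kappa'}\alpha&\ge c_{u,\tau}(\kappa)+\E_\kappa\alpha+|\bar\kappa-\bar\kappa'|^2/\tau^2,\\
c_{u',\tau}(\kappa)+\E_\kappa\alpha_*&\ge c_{u',\tau}(\kappa')+\E_{\kappa'}\alpha_*+|\bar\kappa-\bar\kappa'|^2/\tau^2 .
\end{align*}
Expanding the squares in the definition of the cost,
\[
c_{u,\tau}(\kappa')-c_{u',\tau}(\kappa')-c_{u,\tau}(\kappa)+c_{u',\tau}(\kappa)
=\frac{4\ip{\bar\kappa-\bar\kappa',u-u'}}{\tau^2}
\le\frac{2|\bar\kappa-\bar\kappa'|^2}{\tau^2}+2 .
\]
When we add the two optimality inequalities, the terms $|\bar\kappa-\bar\kappa'|^2$ cancel. This leaves
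\[
\E_\kappa(\alpha-\alpha_*)\le\E_{\kappa'}(\alpha-\alpha_*)+2\le4,
\]
where the last step holds because $(u',\tau)$ is good and prices lie in $[0,L]$. Hence
\[
\E_\kappa(\alpha-\alpha_*)_+\le4+\E_\kappa(\alpha_*-\alpha)_+\le5+L\cdot\kappa\{\alpha_*>\alpha+1\}.
\]
Sum over $u\notin S$ with weights $a(u)$, and use~\eqref{eq:cross} in the other direction. The total is at most $5\Gamma+4hL/R_0\le6\Gamma$. By Markov's inequality,
\begin{equation}\label{eq:close}
g\{\alpha_*<\alpha-600\}\le a(S)+\Gamma/100\le0.02\,\Gamma .
\end{equation}

\textbf{Step 6: the reply.} Apply Lemma~\ref{lem:reply} with reference vector $2\pi$ and levels $601\le j\le L$. For each $x$ with $\alpha(x)\ge601$, Alice puts mass $g(x)$ on the pair $(x,\lfloor\alpha(x)\rfloor)$. The tests are
\[
G_{x,j}=\{\mu\in P_1:\alpha_\mu(x)\ge j-600\},
\]
and by~\eqref{eq:tail} they have strength $b_j=\log R_{j-601}$. By~\eqref{eq:high} we may take $Q=R_0$. Condition (a) follows from~\eqref{eq:sat} for $j<L$, and from $R_L\ge s^7$ for $j=L$. Condition (b) follows from~\eqref{eq:high} and~\eqref{eq:close}. Condition (c) holds with $B=O(K^{601})$.
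\end{proof}

\subsection{Pricetree Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Each round begins with Lemma~\ref{lem:core}. It remains to handle the core instance.

For $p=1$, let $\F=\{f:\cost(f)\le1\}$, which captures $y$ by (C1). The features $\xi_{u,v}(f)=f(u,v)|u-v|$, with all $\beta_i=1$, have depth $L$, because $2s^6\le2^{K^L}$. So Lemma~\ref{lem:features} applies with $\delta=c_0/L$.

For $p=2$, take $\gamma$ from Lemma~\ref{lem:rare}, and let $\delta$ be a small constant multiple of $1/\sqrt L$. If $\F_\gamma$ captures $y$, use Lemmas~\ref{lem:euclid} and~\ref{lem:features}, noting that $\log L=O(\sqrt L)$. Otherwise use Lemma~\ref{lem:rare}.

Alice starts each reply with $O(1)$ bits that say which case applies. So each round either stops with an answer at distance $O(L^{1/p})$, or has rate $B=K^{O(1)}$.

In preprocessing we build a node for every sequence of replies of total length at most $100B\log n$, using independent random bits at each node. There are at most $2n^{100B}$ such sequences. Each node takes expected time $\poly(n,s,d)$ to build and $\poly(s,d)$ space to store. The weights and the tests are not stored. A query follows its replies down the tree. It visits $O(B\log n)$ nodes and solves programs of size $\poly(s,d)$ at each one. By Lemma~\ref{lem:tree}, it stops inside the tree with probability at least $0.99$.

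Finally, choose $K=\max\{2,\lfloor(\log s)^{C_1/c^p}\rfloor\}$ for a large constant $C_1$. Then $L=O(1+c^p/C_1)$. If $c$ exceeds a large enough constant, then $K\le\log s$ and the approximation is at most $c$. Also $B\le C(\log s)^{C/c^p}$ for a suitable $C$.
\end{proof}

\paragraph{Precision.}
We described the algorithm with exact arithmetic. All its programs are linear or convex quadratic, and so are solvable in polynomial time on rational data~\cite{KTK80}. Euclidean lengths, logarithms and the embedding in Lemma~\ref{lem:core} are needed only to relative accuracy $1/\poly(s)$. Lengths can be rounded up to multiples of a common unit, which preserves the triangle inequality. The vectors $\pi$ and $m$ come from programs with $n$ blocks, and Bob stores them rounded to $\poly(s)$ bits, rounding $\pi$ upward. Since every $R_j$ has only $(\log s)^{O(1)}$ bits, this changes the estimates above by less than $s^{-10}$, which their slack absorbs.

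\subsection{Lower Bound}

The notation in this subsection is independent of the algorithm. The hypothesis $K\ge800$ makes $s$ and $n$ large enough for all the numerical estimates below.

\paragraph{The hard distribution.}
Let $\ell=\lceil4(2c)^p\rceil\le5(2c)^p$ and $M=K\ell$. Let $U$ be the family of $\ell$-element subsets of $[M]$, and let $t=\lceil\log|U|\rceil+2$. A \emph{block} is a function $x:U\to\mathbb F_2^t$, so it has $D=t|U|$ bits. Since $|U|\le(eK)^\ell$,
\begin{equation}\label{eq:size}
MD\le4K\ell(eK)^{2\ell}\le K^{4\ell}\le\sqrt{\log s}.
\end{equation}
For $i\in[M]$, let $S_i=\{u\in U:i\in u\}$. Each $u$ lies in exactly a $1/K$ fraction of the sets $S_i$.

To \emph{perturb} a block, pick $i\in[M]$ uniformly, keep the values on $S_i$, and resample all other values uniformly. A \emph{string} consists of $k=\lceil16\ln n\rceil$ blocks. It is perturbed by perturbing its blocks independently.

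\paragraph{From strings to distributions.}
A \emph{sharing} of a block $x$ is a tuple of blocks $(g_1,\dots,g_M)$ with sum $x$, such that each $g_i$ vanishes on $S_i$. Every block has the same number of sharings, which is positive and at most $2^{MD}$.

By the Gilbert--Varshamov bound, $m$-bit strings can be encoded by $6m$-bit codewords at pairwise Hamming distance at least $1.5m$. Encode a pair $(j,g)$, where $j\in[k]$ and $g$ is a sharing, by concatenating the codewords of $g_1,\dots,g_M$ (with $m=D$) and the codeword of $j$ (with $m=\lceil\log s\rceil$). By~\eqref{eq:size}, this has at most $12\lceil\log s\rceil$ bits.

For a string $x=(x^1,\dots,x^k)$, let $\mu_x$ be uniform on the encodings of all pairs $(j,g)$ in which $g$ is a sharing of $x^j$. Its support has at most $k2^{MD}\le s$ points. Let $r=(6D)^{1/p}$.

\begin{lemma}\label{lem:gap}
If $y$ is a perturbation of $x$, then $W_1(\mu_x,\mu_y)\le r$. If $x$ and $y$ are independent uniform strings, then $W_1(\mu_x,\mu_y)>cr$ with probability at least $1-n^{-2}$.
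\end{lemma}

\begin{proof}
Suppose that $y^j-x^j$ vanishes on $S_i$. Adding it to $g_i$ is a bijection from the sharings of $x^j$ to those of $y^j$. It changes one codeword, so it moves each point by at most $r$.

Call $j$ \emph{separated} if $x^j(u)\ne y^j(u)$ for all $u\in U$. For independent strings this has probability at least $1-|U|2^{-t}\ge3/4$. By Hoeffding's inequality, at least half the blocks are separated with probability at least $1-e^{-k/8}\ge1-n^{-2}$.

Suppose that sharings of $x^j$ and $y^j$ differ only on a set $I\subseteq[M]$ with $|I|\le\ell$. Choose $u\in U$ containing $I$. The shares indexed by $I$ vanish at $u$, so $x^j(u)=y^j(u)$. Thus, for separated $j$, any two sharings differ in at least $\ell+1$ codewords. Points with different labels $j$ differ in at least $1.5\log s\ge1.5D(\ell+1)$ bits. So half the mass of $\mu_x$ is at Hamming distance at least $1.5D(\ell+1)$ from the support of $\mu_y$. Hence
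\[
W_1(\mu_x,\mu_y)\ge\frac r2\left(\frac{\ell+1}4\right)^{1/p}>cr. \qedhere
\]
\end{proof}

\paragraph{Perturbation destroys information.}
Let $\lambda=1/D$. Expectations and norms below are with respect to the uniform measure.

\begin{lemma}\label{lem:hyper}
Let $A$ be a set of strings of measure $\alpha>0$. Let $h(x)=\Pr[y\in A]/\alpha$, where $y$ is a perturbation of $x$. Then $\E h=1$ and $\E h^{1+\lambda}\le\alpha^{-4\lambda/K}$.
\end{lemma}

\begin{proof}
Perturbation preserves the uniform measure, so $\E h=1$. Let $T$ be the averaging operator of the perturbation on one block. Let $g\ge0$ have mean $1$, and let $g_i$ be its conditional expectation given the values on $S_i$. Then $Tg=\frac1M\sum_ig_i$ and $0\le g_i\le2^D$. For $0\le z\le2^D$,
\[
z^{1+\lambda}-1-(1+\lambda)(z-1)\le4\lambda(z\ln z-z+1).
\]
Indeed, both sides vanish to first order at $z=1$, and $z^\lambda\le2$ gives the same inequality between their second derivatives.

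Write $\Ent g=\E[g\ln g]$. Shearer's inequality~\cite{CGFS86} says that if every coordinate lies in a $1/K$ fraction of the sets $S_i$, then the marginals on these sets have average entropy at least $1/K$ times the joint entropy. Equivalently, $\frac1M\sum_i\Ent g_i\le\frac1K\Ent g$. By convexity,
\[
\E(Tg)^{1+\lambda}\le\frac1M\sum_i\E g_i^{1+\lambda}\le1+\frac{4\lambda}K\Ent g\le\exp\Big(\frac{4\lambda}K\Ent g\Big).
\]
Define $a$ by $1-1/a=4\lambda/(K(1+\lambda))$, so that $1<a\le1+\lambda$. By Jensen's inequality, $\lVert g\rVert_a\ge\exp((1-1/a)\Ent g)$. Therefore $\lVert Tg\rVert_{1+\lambda}\le\lVert g\rVert_a$.

Since $a\le1+\lambda$, Minkowski's inequality extends this bound to $T^{\otimes k}$, as usual for hypercontractive inequalities. Apply it to $\mathbf 1_A/\alpha$, whose $a$-norm is $\alpha^{1/a-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let the dataset be $\mu_{x_1},\dots,\mu_{x_n}$ for independent uniform strings $x_j$, and let the query be $\mu_y$. In the \emph{null} distribution $\mathcal N$, the string $y$ is uniform and independent of the dataset. In the \emph{planted} distribution $\mathcal P$, it is a perturbation of a uniformly chosen $x_j$. By Lemma~\ref{lem:gap}, planted inputs are valid.

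Suppose that the protocol has size at most $n^{K/400}$. Fix its random bits so that it succeeds with probability at least $n^{-1/\log s}$ under $\mathcal P$. Extend it as follows: Alice sends her output index $j$, Bob sends $x_j$, and Alice announces ``accept'' if the distance is at most $cr$ and ``reject'' otherwise. The new protocol has size at most $2n^{1+K/400}$ and read cost at most $2n^{0.9}$. By Lemma~\ref{lem:gap}, it accepts with probability at most $1/n$ under $\mathcal N$.

Each transcript corresponds to a rectangle $A\times B$, where $A$ is a set of queries and $B$ is a set of datasets. Let $\alpha$ and $\beta$ be their measures, so that $\mathcal N(A\times B)=\alpha\beta$. Call the rectangle \emph{large} if
\[
\alpha\ge n^{-K/200}\qquad\text{and}\qquad\beta\ge2^{-3n^{0.9}} .
\]
Each dataset meets at most $2n^{1+K/400}$ rectangles, which bounds the sum of all the $\beta$'s. Each query meets at most $2^{2n^{0.9}}$ rectangles, which bounds the sum of all the $\alpha$'s. So the rectangles that are not large have $\mathcal N$-mass at most $2n^{1-K/400}+2^{-n^{0.9}}\le3/n$. The large rejecting rectangles therefore have $\mathcal N$-mass at least $1-4/n$.

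Fix a large rectangle, and let $h$ be the function of Lemma~\ref{lem:hyper}. Then
\[
\mathcal P(A\times B)=\alpha\cdot\E\Big[\mathbf 1_B\cdot\frac1n\sum_jh(x_j)\Big].
\]
Let $R=n^{0.05}$ and $\tilde h=\min\{h,R\}$. By Lemma~\ref{lem:hyper},
\[
1\ge\E\tilde h\ge1-R^{-\lambda}\alpha^{-4\lambda/K}\ge1-n^{-0.03\lambda}.
\]
By the Chernoff bound for variables in $[0,R]$, the average $\frac1n\sum_j\tilde h(x_j)$ falls below $\E\tilde h-n^{-0.01}$ with probability at most $\exp(-n^{0.93}/2)\le n^{-0.01}\beta$. It follows that
\[
\mathcal P(A\times B)\ge\big(1-3n^{-\lambda/100}\big)\,\mathcal N(A\times B).
\]

Summing over the large rejecting rectangles, the protocol accepts under $\mathcal P$ with probability at most $3n^{-\lambda/100}+4/n\le7n^{-\lambda/100}$. By~\eqref{eq:size} we have $\lambda\ge1/\sqrt{\log s}$, and $n\ge s$. So this probability is less than $n^{-1/\log s}$, a contradiction.
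\end{proof}

\end{document}
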